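\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\St}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Lee--Yang zeros of $O(n)$ ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

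\begin{abstract}
In 1952, Lee and Yang proved that the partition function of an Ising ferromagnet vanishes only at imaginary magnetic fields. Their theorem was extended to spins with two and three components in the 1970s, while the isotropic model with four or more components remained open. We prove the Lee--Yang theorem for the $O(n)$ model for every $n$ and every ferromagnetic pair interaction. The proof also covers $n$-component $\varphi^4$ fields, and anisotropic interactions under an optimal condition.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

This paper concerns the zeros of the partition function of a classical ferromagnet whose spins are unit vectors in $\R^n$.
We write a spin as $\sigma=(\sigma^0,\sigma^\perp)\in\R\times\R^{n-1}$, where $\sigma^0$ is the component along the magnetic field.

\begin{definition}[The $O(n)$ model]
\label{def:model}
Let $\Lambda$ be a finite set, and let a number $J_{xy}\ge0$ be given for each unordered pair of distinct sites.
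The partition function of the $O(n)$ ferromagnet in the field $\zeta\in\C^\Lambda$ is
\begin{equation}
 Z(\zeta)=\int\exp\Bigl\{\sum_{\{x,y\}}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_x\zeta_x\sigma_x^0\Bigr\}\prod_{x\in\Lambda}\dd\sigma_x,
 \label{eq:model}
\end{equation}
where $\dd\sigma_x$ is the uniform probability on the unit sphere of $\R^n$.
\end{definition}

For $n=1$, Lee and Yang \cite{LY} proved that $Z(\zeta)\ne0$ when every $\zeta_x$ has positive real part.
The same conclusion for $n=2,3$ was obtained from the quantum Heisenberg model \cite{Asano,SF,DN}.
Lieb and Sokal \cite{LS} gave a general theory for one and two components.
For $n\ge3$, their result requires the coupling along the field to dominate the sum of the absolute values of the transverse couplings, and so it excludes \eqref{eq:model}.
The lack of a Lee--Yang theorem for $n\ge4$ has been a standing restriction in applications; see \cite{FR1,FR2,LT}.
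The closest recent result known to us is that of Kozitsky \cite{Kozitsky}, for one-dimensional chains and even $n$.

We remove the restriction on the number of components.

\begin{theorem}[Lee--Yang theorem for every $n$]
\label{thm:main}
For every $n\ge1$, every finite $\Lambda$, and all $J_{xy}\ge0$, the partition function \eqref{eq:model} is nonzero whenever $\Re\zeta_x>0$ for all $x$.
In a uniform field, all its zeros are purely imaginary.
\end{theorem}

The proof allows other single-spin measures, anisotropic couplings, and complex transverse fields in the region
\begin{equation}
 \D=\{h\in\C^n:\Re h^0>|\Im h^\perp|\}.
 \label{eq:region}
\end{equation}
Regions of this kind go back to Dunlop \cite{Dunlop} and to \cite{LS}.

\begin{definition}[Lee--Yang measures]
\label{def:ly}
A Lee--Yang measure is a nonzero positive measure $\mu$ on $\R^n$, invariant under orthogonal maps, such that $\int e^{c|\sigma|^2}\mu(\dd\sigma)<\infty$ for all real $c$ and $\int e^{\zeta\sigma^0}\mu(\dd\sigma)\ne0$ for $\Re\zeta>0$.
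\end{definition}

\begin{theorem}[Anisotropic couplings and vector fields]
\label{thm:general}
Order the finite set $\Lambda$.
For $x<y$, let $J_{xy}=J_{yx}\ge0$, and let $T_{xy}$ be a real $(n-1)\times(n-1)$ matrix with operator norm
\begin{equation}
 \|T_{xy}\|\le J_{xy}.
 \label{eq:anisotropy}
\end{equation}
Put $\gamma_x=\sum_{y\ne x}J_{xy}$, and let $\mu_x$ be measures such that $e^{-\gamma_x|\sigma|^2/2}\mu_x(\dd\sigma)$ is a Lee--Yang measure.
Then
\begin{equation}
 Z(h)=\int\exp\Bigl\{\sum_{x<y}\bigl(J_{xy}\sigma_x^0\sigma_y^0+\sigma_x^\perp\cdot T_{xy}\sigma_y^\perp\bigr)+\sum_xh_x\cdot\sigma_x\Bigr\}\prod_x\mu_x(\dd\sigma_x)
 \label{eq:general}
\end{equation}
has no zero in $\D^\Lambda$.
The hypothesis on $\mu_x$ holds, whatever the couplings, for the uniform measure on a centered sphere and for $e^{-\lambda|\sigma|^4-b|\sigma|^2}\dd^n\sigma$ with $\lambda>0$ and $b\in\R$.
\end{theorem}

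For diagonal $T_{xy}$, condition \eqref{eq:anisotropy} replaces the sum in the condition of Lieb and Sokal by a maximum.
It cannot be weakened, even for two spins (Proposition~\ref{prop:sharp}).
As consequences, in any nonzero field and at any temperature, the $O(n)$ model on $\mathbb Z^d$ has an analytic pressure and exponentially decaying truncated two-point functions (Corollary~\ref{cor:decay}).

The plan of the proof is taken from the work of Wang and Yin \cite{WY} on powers of generalized gamma convolutions.
They embed the transformation under study in a flow and follow the logarithmic derivative of the Laplace transform, which is the Stieltjes transform of the Thorin measure.
They prove that the generator of this nonlinear evolution has a positive minimum property, integrate it by Euler steps, and identify the result through a linear equation.
An approximation by Thorin measures with finitely many atoms ends their argument.
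The Lee--Yang property is also a statement about Thorin measures: in a uniform field it says that $Z(0)/Z(\sqrt s)$ is the Laplace transform of a generalized gamma convolution, whose Thorin measure counts the zeros.
We follow the same steps, with the coupling strength as time.
No theorem of \cite{WY} is used, and the gamma--Dirichlet formula that gives positivity there is replaced by a geometric argument.

One obstacle is the choice of the flow.
The operator $\exp(t\nabla_x\cdot\nabla_y)$, which switches on one bond, does not preserve the absence of zeros in $\D^\Lambda$ when $n\ge3$ (Remark~\ref{rem:bond}).
We complete the square and use $\exp(t(\nabla_x+\nabla_y)^2/2)$, which for unit spins differs from it by a constant factor.
In coordinates where $\D$ is the tube over a light cone, its generator is a wave operator.
At a simple zero on the boundary of the tube, the second derivatives have one sign in timelike directions and the opposite sign in directions tangent to the zero set.
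In a Lorentz frame adapted to that zero, all the terms of the wave operator therefore have the same sign, regardless of their number.

Another obstacle is that zeros could enter the tube at singular points or from infinity, where this local calculation says nothing.
We therefore propagate a bound on the logarithmic derivative instead of following the zeros.
The normalized translates of a polynomial obeying such a bound lie in a compact set, and this makes the Euler estimate uniform over the tube.

Section~\ref{sec:preliminaries} introduces stable polynomials and Thorin measures.
The sign of the generator is found in Section~\ref{sec:generator}, and the evolution is constructed in Section~\ref{sec:evolution}.
Section~\ref{sec:identification} identifies it with a ferromagnetic interaction, Section~\ref{sec:completion} proves Theorems~\ref{thm:main} and~\ref{thm:general}, and Section~\ref{sec:consequences} gives the applications.

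\paragraph{Notation.}
The standard basis of $\C^n$ is $e_0,\ldots,e_{n-1}$, with corresponding derivatives $\partial_0,\ldots,\partial_{n-1}$.
The product $z\cdot w=\sum_a z^aw^a$ is bilinear, and $|z|$ is the Hermitian norm.
We write $\mathcal O$ for the group of real orthogonal $n\times n$ matrices that fix $e_0$.
Hurwitz's theorem is used in the following form: a locally uniform limit of zero-free holomorphic functions on a connected open subset of $\C^N$ is zero-free or identically zero.

\paragraph{Disclosure and status.}
This manuscript was written by an AI system and has not been refereed.
Its account of earlier work may be incomplete for recent preprints.

\section{Preliminaries}
\label{sec:preliminaries}

The evolution will be carried out for polynomials.
This section sets up the relevant class and shows how its members approximate the transforms of Lee--Yang measures.

\subsection{Stable polynomials}

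Consider the open light cone, the tube over it, and the wave operator:
\[
 C=\{u\in\R^n:u^0>|u^\perp|\},\qquad
 \Omega=C+i\R^n,\qquad
 \Box=\partial_0^2-\sum_{a=1}^{n-1}\partial_a^2.
\]
The substitution
\begin{equation}
 h=(z^0,iz^\perp)
 \label{eq:substitution}
\end{equation}
maps $\Omega$ onto $\D$ and turns $\Box$ into the Laplacian $\Delta$ in $h$.
Both $\Omega$ and $\D$ are open convex cones, hence closed under addition, and both are invariant under $\mathcal O$.

\begin{definition}[Stable polynomials]
A complex polynomial on $\C^n$ is \emph{stable} if it has no zero in $\Omega$.
Fix an integer $k\ge1$.
For $R>0$, let $\St_R$ be the set of stable polynomials $f$ of degree at most $k$ such that
\[
 |\partial_0f(z)|\le R\,|f(z)|,\qquad z\in\Omega.
\]
\end{definition}

This is stability with respect to the cone $C$, in the sense of \cite{JT}, up to a factor $i$ in the variable.

Let $p$ be a polynomial in one variable with $p(0)\ne0$ and no zero in $\Re r>0$.
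Let $U_p$ be the counting measure of the negatives of its zeros, with multiplicities.
It is a positive measure on $\{b\ne0:\Re b\ge0\}$, and
\begin{equation}
 \frac{p'(r)}{p(r)}=\int\frac{U_p(\dd b)}{r+b},
 \qquad\text{so that}\qquad
 \Re\frac{p'(0)}{p(0)}=\int\Re\frac1b\,U_p(\dd b)\ge0.
 \label{eq:stieltjes}
\end{equation}
Thus $U_p$ plays the role of a Thorin measure for $1/p$, with complex rates allowed.

\begin{lemma}[Translation into the tube]
\label{lem:shift}
If $f$ is stable of degree at most $k$ and $\delta>0$, then $f(\,\cdot+\delta e_0)\in\St_{k/\delta}$.
\end{lemma}

\begin{proof}
For $z\in\Omega$, the polynomial $p(r)=f(z+(\delta+r)e_0)$ has no zero in $\Re r\ge-\delta$.
Hence $U_p$ has mass at most $k$ and is carried by $|b|\ge\delta$.
The first identity in \eqref{eq:stieltjes} gives $|p'(0)/p(0)|\le k/\delta$.
\end{proof}

\begin{lemma}[Quadratic factors]
\label{lem:quadratic}
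If $h\in\D$, then $h\cdot h\notin(-\infty,0]$.
\end{lemma}

\begin{proof}
Use \eqref{eq:substitution} with $z=u+iv$ and $u\in C$, and put $[u,v]=u^0v^0-u^\perp\cdot v^\perp$.
Then $h\cdot h=[u,u]-[v,v]+2i[u,v]$.
If this number is real, then $|v^0|=|u^\perp\cdot v^\perp|/u^0\le|v^\perp|$.
In that case $[v,v]\le0$ and $h\cdot h\ge[u,u]>0$.
\end{proof}

\subsection{Thorin measures}

The following factorization is classical; compare \cite{Newman75}.

\begin{lemma}[Product formula]
\label{lem:product}
Let $\nu$ be a nonzero even positive measure on $\R$ with $\int e^{cu^2}\nu(\dd u)<\infty$ for all $c$.
Suppose that $L(\zeta)=\int e^{\zeta u}\nu(\dd u)$ has no zero in $\Re\zeta>0$.
Then
\begin{equation}
 L(\zeta)=L(0)\prod_j\bigl(1+\zeta^2/b_j\bigr),\qquad b_j>0,\qquad\sum_jb_j^{-1}<\infty,
 \label{eq:product}
\end{equation}
where the product may be empty.
\end{lemma}

\begin{proof}
Since $|\zeta u|\le\varepsilon|\zeta|^2+u^2/(4\varepsilon)$, we have
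\begin{equation}
 |L(\zeta)|\le C_\varepsilon e^{\varepsilon|\zeta|^2}\qquad\text{for every }\varepsilon>0.
 \label{eq:growth}
\end{equation}
By evenness, $L(\zeta)=W(\zeta^2)$, where $W$ is entire of order at most one, has nonnegative Taylor coefficients, and vanishes only at negative numbers $-b_j$.
Hadamard's factorization gives a real $c$ with
\[
 \frac{W'(s)}{W(s)}=c-\sum_j\Bigl(\frac1{b_j}-\frac1{s+b_j}\Bigr).
\]
The left side is nonnegative for $s>0$.
Letting $s\to\infty$ shows that $\sum_jb_j^{-1}\le c$.
Hence $W(s)=W(0)e^{as}\prod_j(1+s/b_j)$ with $a\ge0$, and \eqref{eq:growth} forces $a=0$.
\end{proof}

With $U=\sum_j\delta_{b_j}$, formula \eqref{eq:product} reads
\[
 \frac{L(0)}{L(\sqrt s)}=\exp\Bigl\{-\int\log(1+s/b)\,U(\dd b)\Bigr\}.
\]
This is the Laplace transform of the generalized gamma convolution with Thorin measure $U$ \cite[Section~3.1]{Bondesson}.
Keeping finitely many atoms of $U$ gives the approximation we need.

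\begin{lemma}[Finite approximation]
\label{lem:approximation}
Let $\mu$ be a Lee--Yang measure and $\widehat\mu(h)=\int e^{h\cdot\sigma}\mu(\dd\sigma)$.
There are polynomials $P_N$ without zeros in $\D$ that converge to $\widehat\mu$ pointwise on $\C^n$ and satisfy
\[
 \sup_N|P_N(h)|\le C_\varepsilon e^{\varepsilon|h|^2}\qquad\text{for every }\varepsilon>0.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:product} to the image of $\mu$ under $\sigma\mapsto\sigma^0$.
Orthogonal invariance gives $\widehat\mu(h)=L(0)\prod_j(1+h\cdot h/b_j)$ for real $h$, and hence for complex $h$.
Let $P_N$ be the same expression with the product restricted to $j\le N$.
It has no zero in $\D$ by Lemma~\ref{lem:quadratic}.
Finally, $|P_N(h)|\le L(|h|)$, and \eqref{eq:growth} applies.
\end{proof}

\section{Differentiation along the flow and a positive generator}
\label{sec:generator}

We compute the velocity of the logarithmic derivative under $\partial_tf=\Box f$.
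It is the value of the wave operator at a zero of an auxiliary polynomial, and this will determine its sign at an extremal point.

\subsection{Differentiating the logarithmic derivative}

For a polynomial $g$ with $g(0)=1$, put
\begin{equation}
 m(g)=\partial_0g(0),\qquad
 \mathcal G(g)=\Box\bigl(\partial_0g-m(g)\,g\bigr)(0).
 \label{eq:generator}
\end{equation}
Suppose that $f(z)\ne0$, and let $g=f(z+\cdot\,)/f(z)$ and $f^\tau=f+\tau\Box f$.
Then $m(g)=\partial_0f(z)/f(z)$, and direct substitution gives
\begin{equation}
 f^\tau(z)=f(z)\bigl(1+\tau\Box g(0)\bigr),\qquad
 \frac{\partial_0f^\tau(z)}{f^\tau(z)}=m(g)+\frac{\tau\,\mathcal G(g)}{1+\tau\Box g(0)},
 \label{eq:one-step}
\end{equation}
the second identity holding when the denominator is nonzero.
Thus $\mathcal G$ generates the evolution of $\partial_0f/f$.
Note that the polynomial $\partial_0g-m(g)g$ vanishes at the origin.

\subsection{The wave operator at a boundary zero}

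The next lemma is the only step of the evolution argument that uses the shape of the cone.

\begin{lemma}[Sign of the wave operator]
\label{lem:sign}
Let $F$ be a stable polynomial with $F(0)=0$ and $\partial_0F(0)>0$.
Then $\Re\Box F(0)\ge0$.
\end{lemma}

\begin{proof}
We may assume that $\partial_0F(0)=1$.
Write $F(z)=\ell(z)+q(z)+O(|z|^3)$, where $\ell$ is linear and $q$ is a quadratic form.
Let $Q(u)=\Re q(u)$ for $u\in\R^n$.
For every orthonormal basis $e_1,\ldots,e_{n-1}$ of the transverse space,
\begin{equation}
 \tfrac12\Re\Box F(0)=Q(e_0)-\sum_{a=1}^{n-1}Q(e_a).
 \label{eq:trace}
\end{equation}

\emph{The linear term.}
The form $\ell$ is the limit of the stable polynomials $F(\varepsilon z)/\varepsilon$ as $\varepsilon\downarrow0$, and $\ell(e_0)=1$.
It is therefore stable by Hurwitz's theorem.
For real $v$, it vanishes at $iv-i\ell(v)e_0$, a point whose real part is $\Im\ell(v)\,e_0$.
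Hence $\Im\ell(v)\le0$.
Applying this also to $-v$ shows that $\ell$ is real on $\R^n$.
As it has no zero in the connected set $C$, it is positive there.

\emph{Directions in the cone.}
For $u\in C$, the polynomial $p(r)=F(ru)/r$ has no zero in $\Re r>0$.
Moreover, $p(0)=\ell(u)>0$ and $p'(0)=q(u)$.
By \eqref{eq:stieltjes} and continuity,
\begin{equation}
 Q(u)\ge0,\qquad u\in\overline C.
 \label{eq:timelike}
\end{equation}
This proves the lemma for $n=1$, so assume $n\ge2$.

\emph{Tangent directions.}
Let $v\in\R^n$ satisfy $\ell(v)=0$.
For $\Re r>0$, the point $i\varepsilon v+\varepsilon^2re_0$ lies in $\Omega$, and
\[
 \varepsilon^{-2}F(i\varepsilon v+\varepsilon^2re_0)\longrightarrow r-q(v)\qquad(\varepsilon\downarrow0)
\]
locally uniformly in $r$.
By Hurwitz's theorem, the limit has no zero in $\Re r>0$.
Therefore
\begin{equation}
 Q(v)\le0\qquad\text{if }v\in\R^n\text{ and }\ell(v)=0.
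 \label{eq:tangent}
\end{equation}

\emph{The adapted frame.}
Since $\ell$ is positive on $C$, we can choose the transverse basis so that $\ell(z)=z^0+\theta z^1$ with $0\le\theta\le1$.
By \eqref{eq:tangent}, $Q(e_a)\le0$ for $a\ge2$.
In view of \eqref{eq:trace}, it is enough to prove $Q(e_0)\ge Q(e_1)$.
Put
\[
 u=e_0-\theta e_1\in\overline C,\qquad v=e_1-\theta e_0,\qquad\text{so that }\ell(v)=0.
\]
The mixed terms cancel in $Q(u)-Q(v)$, and \eqref{eq:timelike} and \eqref{eq:tangent} give
\[
 (1-\theta^2)\bigl(Q(e_0)-Q(e_1)\bigr)=Q(u)-Q(v)\ge0.
\]
This settles the case $\theta<1$.
If $\theta=1$, then $u=-v$, so $Q(u)=0$.
For $\varepsilon>0$, the vector $u+\varepsilon(e_0+e_1)$ belongs to $\overline C$, and hence
\[
 0\le Q\bigl(u+\varepsilon(e_0+e_1)\bigr)=2\varepsilon\bigl(Q(e_0)-Q(e_1)\bigr)+\varepsilon^2Q(e_0+e_1).
\]
Divide by $\varepsilon$ and let $\varepsilon\downarrow0$.
\end{proof}

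\subsection{The generator at an extremal point}

We can now prove the counterpart of the positive minimum property in \cite{WY}.
When the logarithmic derivative reaches the boundary of the disc that contains its values, its velocity does not point outward.

\begin{lemma}[Inward velocity]
\label{lem:inward}
Let $g\in\St_R$ satisfy $g(0)=1$ and $|m(g)|=R$.
Then $\Re\bigl(\overline{m(g)}\,\mathcal G(g)\bigr)\le0$.
\end{lemma}

\begin{proof}
Write $m=m(g)$ and
\[
 F=-\overline m\,(\partial_0g-mg)=R^2g-\overline m\,\partial_0g.
\]
Then $F(0)=0$ and $\Box F(0)=-\overline m\,\mathcal G(g)$.
There is nothing to prove if $F\equiv0$, so assume otherwise.

Because $g\in\St_R$, the function $F/g=R^2-\overline m\,\partial_0g/g$ has nonnegative real part on $\Omega$.
It is the limit of the zero-free functions $F/g+\varepsilon$ as $\varepsilon\downarrow0$, so $F$ is stable by Hurwitz's theorem.
Near $r=0$ we have
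\[
 \frac{F(re_0)}{g(re_0)}=\alpha r^j+O(r^{j+1}),\qquad\alpha\ne0,\quad j\ge1.
\]
The real part is nonnegative for $\Re r>0$, so $\Re(\alpha e^{ij\phi})\ge0$ for all $|\phi|<\pi/2$.
This forces $j=1$ and $\alpha>0$.
Thus $\partial_0F(0)=\alpha>0$, and Lemma~\ref{lem:sign} applies.
\end{proof}

\section{Evolution of stable polynomials}
\label{sec:evolution}

Lemma~\ref{lem:inward} concerns one polynomial at one point.
Compactness turns it into an estimate for an Euler step that is uniform on $\Omega$, and this estimate can be iterated.
The degree bound $k$ is fixed throughout, so all norms on our space of polynomials are equivalent.

\subsection{A uniform estimate for one step}

\begin{lemma}[Compactness]
\label{lem:compact}
For $0<R_0<R_1<\infty$, the set
\[
 \K=\{(g,R):R_0\le R\le R_1,\ g\in\St_R,\ g(0)=1\}
\]
is compact.
\end{lemma}

\begin{proof}
Let $(g_j,R^{(j)})$ be a sequence in $\K$.
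Along a subsequence, $R^{(j)}\to R$ and $g_j/\|g_j\|\to g_*$ with $\|g_*\|=1$.
The limit is stable by Hurwitz's theorem, and it belongs to $\St_R$.
The inequality $|\partial_0g_*|\le R|g_*|$ holds on the segment from $0$ to $e_0$, so Gronwall's lemma gives
\[
 0<|g_*(e_0)|\le e^R|g_*(0)|.
\]
Hence $1/\|g_j\|=g_j(0)/\|g_j\|$ converges to $g_*(0)\ne0$.
It follows that $g_j\to g_*/g_*(0)$, and $(g_*/g_*(0),R)\in\K$.
\end{proof}

\begin{lemma}[One Euler step]
\label{lem:step}
Let $0<R_0<R_1<\infty$ and $\eta>0$.
There is $\tau_0>0$ such that, for $0<\tau\le\tau_0$ and $R_0\le R\le R_1$,
\[
 f\in\St_R\quad\Longrightarrow\quad f+\tau\Box f\in\St_{R+\eta\tau}.
\]
\end{lemma}

\begin{proof}
The functions $m(g)$, $\mathcal G(g)$, and $\Box g(0)$ are continuous, and hence bounded, on $\K$.
We claim that for all sufficiently small $\tau>0$,
\begin{equation}
 |m(g)+\tau\mathcal G(g)|\le R+\eta\tau/2,\qquad(g,R)\in\K.
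 \label{eq:uniform-step}
\end{equation}
Otherwise there are $\tau_j\downarrow0$ and points $(g_j,R^{(j)})\in\K$ violating this inequality, and we may assume that they converge to $(g,R)\in\K$.
Passing to the limit gives $|m(g)|\ge R$.
On the other hand, $|m(g_j)|\le R^{(j)}$, because the origin lies in the closure of $\Omega$.
Thus $|m(g)|=R$.
Squaring the violated inequality and using $|m(g_j)|\le R^{(j)}$ once more, we find
\[
 2\Re\bigl(\overline{m(g_j)}\,\mathcal G(g_j)\bigr)+\tau_j|\mathcal G(g_j)|^2\ge\eta R^{(j)}.
\]
The limit of this inequality contradicts Lemma~\ref{lem:inward}, and \eqref{eq:uniform-step} follows.

Now let $f\in\St_R$ and $z\in\Omega$.
Since $z+\Omega\subset\Omega$, the polynomial $g=f(z+\cdot\,)/f(z)$ satisfies $(g,R)\in\K$.
For small $\tau$, the first identity in \eqref{eq:one-step} shows that $f^\tau(z)\ne0$.
The second identity and \eqref{eq:uniform-step} give
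\[
 |\partial_0f^\tau(z)/f^\tau(z)|\le R+\eta\tau/2+O(\tau^2).
\]
The required smallness of $\tau$ and the implied constant depend only on $\K$ and $\eta$.
\end{proof}

\subsection{Invariance by Euler approximation}

The operator $\Box$ lowers degrees, so $e^{t\Box}f=\sum_jt^j\Box^jf/j!$ is a finite sum for every polynomial $f$.

\begin{theorem}[Preservation of stability]
\label{thm:evolution}
Let $t\ge0$.
Then $e^{t\Box}$ maps each $\St_R$ into itself, and it maps stable polynomials to stable polynomials.
Equivalently, $e^{t\Delta}$ preserves the set of polynomials without zeros in $\D$.
\end{theorem}

\begin{proof}
Let $f\in\St_R$ and $t,\eta>0$.
Apply Lemma~\ref{lem:step} with $R_0=R$ and $R_1=R+\eta t$, and take $\tau=t/N\le\tau_0$.
By induction,
\[
 (1+\tau\Box)^jf\in\St_{R+j\eta\tau},\qquad0\le j\le N.
\]
As $N\to\infty$, the last iterate converges to $e^{t\Box}f$.
This limit is not the zero polynomial, since $e^{t\Box}$ is invertible.
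By Hurwitz's theorem it is stable, and it lies in $\St_{R+\eta t}$.
Letting $\eta\downarrow0$ proves the first assertion.

If $f$ is any stable polynomial, choose $k$ at least as large as its degree.
By Lemma~\ref{lem:shift} and the first assertion, $e^{t\Box}f$ has no zero in $\Omega+\delta e_0$ for any $\delta>0$.
These sets cover $\Omega$.
The statement about $\Delta$ follows from \eqref{eq:substitution}.
\end{proof}

For $n=1$, this is the classical fact that the backward heat flow keeps the zeros of a polynomial in a horizontal half-plane; compare \cite{deBruijn}.
The passage from a boundary condition to invariance is in the spirit of Nagumo's theorem \cite{Nagumo}.

\section{Identification by Gaussian averaging}
\label{sec:identification}

We now identify the evolution with multiplication of the spin measure by the exponential of a square.
This is the classical Gaussian transformation.
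The use of differential operators in the fields together with polynomial approximation follows Lieb and Sokal \cite{LS}.

Call a linear map $A:(\R^n)^\Lambda\to\R^n$ a \emph{block spin} if
\[
 A\sigma=\sum_xc_xO_x\sigma_x,\qquad c_x\ge0,\quad O_x\in\mathcal O.
\]
Its transpose, extended to complex vectors, is given by $(A^{\mathsf T}w)_x=c_xO_x^{\mathsf T}w$.
In particular,
\begin{equation}
 \D^\Lambda+A^{\mathsf T}\D\subset\D^\Lambda.
 \label{eq:block-inclusion}
\end{equation}

\begin{theorem}[Squares of block spins]
\label{thm:identification}
Let $\nu_x$, $x\in\Lambda$, be Lee--Yang measures, and let $A_1,\ldots,A_L$ be block spins.
Then
\[
 Z(h)=\int\exp\Bigl\{\frac12\sum_{l=1}^L|A_l\sigma|^2+\sum_xh_x\cdot\sigma_x\Bigr\}\prod_x\nu_x(\dd\sigma_x)
\]
is a locally uniform limit of polynomials without zeros in $\D^\Lambda$, and it has no zero in $\D^\Lambda$.
\end{theorem}

\begin{proof}
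Let $\xi,\xi_1,\ldots,\xi_L$ be independent standard Gaussian vectors in $\R^n$.

\emph{The linear equation.}
For a polynomial $p$ on $\C^n$, both $e^{t\Delta}p$ and $\E p(\,\cdot+\sqrt{2t}\,\xi)$ solve $\partial_tp_t=\Delta p_t$ with initial value $p$.
This is a linear differential equation in a finite-dimensional space, so the two solutions agree.
By Theorem~\ref{thm:evolution}, if $p$ has no zero in $\D$, then neither does $\E p(\,\cdot+\xi)$.

\emph{One block spin.}
Let $P$ be a polynomial without zeros in $\D^\Lambda$, let $A$ be a block spin, and fix $h\in\D^\Lambda$.
Choose $\delta>0$ so small that $h'=h-\delta A^{\mathsf T}e_0$ is still in $\D^\Lambda$.
By \eqref{eq:block-inclusion}, the polynomial $p(w)=P(h'+A^{\mathsf T}w)$ has no zero in $\D$.
Therefore
\[
 \E P(h+A^{\mathsf T}\xi)=\E p(\delta e_0+\xi)\ne0.
\]
The left side is again a polynomial in $h$, so the argument can be repeated.
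With $\Xi=\sum_lA_l^{\mathsf T}\xi_l$, we conclude that $\E P(h+\Xi)$ has no zero in $\D^\Lambda$.

\emph{Passage to the limit.}
We have $\E e^{\Xi\cdot\sigma}=\exp\{\frac12\sum_l|A_l\sigma|^2\}$.
The integrability in Definition~\ref{def:ly} justifies Fubini's theorem, which gives
\[
 Z(h)=\E\prod_x\widehat\nu_x(h_x+\Xi_x).
\]
Let $P_{x,N}$ approximate $\widehat\nu_x$ as in Lemma~\ref{lem:approximation}, and put
\[
 Z_N(h)=\E\prod_xP_{x,N}(h_x+\Xi_x).
\]
These polynomials have no zero in $\D^\Lambda$.
Their integrands are bounded by a constant times $\exp\{2\varepsilon|h|^2+2\varepsilon|\Xi|^2\}$, uniformly in $N$, and this bound is integrable for small $\varepsilon$.
Thus the $Z_N$ are locally uniformly bounded and converge pointwise to $Z$.
By Montel's theorem, the convergence is locally uniform.
The entire function $Z$ is not identically zero, because $Z(0)>0$, and Hurwitz's theorem finishes the proof.
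\end{proof}

\section{Proof of the main theorems}
\label{sec:completion}

We first check the hypothesis on the two standard single-spin measures.
Both facts are known; see \cite{SG,DN,Kozitsky} for the quartic measure.

\begin{lemma}[Spheres and quartic measures]
\label{lem:examples}
The uniform measure on a centered sphere in $\R^n$ is a Lee--Yang measure.
So is $e^{-\lambda|\sigma|^4-b|\sigma|^2}\dd^n\sigma$, for all $\lambda>0$ and $b\in\R$.
\end{lemma}

\begin{proof}
For the unit sphere, $\int e^{\zeta\sigma^0}\dd\sigma=\Gamma(n/2)(2/\zeta)^{n/2-1}I_{n/2-1}(\zeta)$.
Its zeros are imaginary by Lommel's theorem that the Bessel function $J_\alpha$ has only real zeros for $\alpha>-1$ \cite[Section~15.25]{Watson}.
Other radii follow by scaling.

For an integer $j\ge1$ and $\rho>0$, project the uniform measure on the sphere of radius $\sqrt\rho$ in $\R^{n+2+2j}$ onto the first $n$ coordinates.
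The result is a Lee--Yang measure with density proportional to $(1-|\sigma|^2/\rho)_+^j$.
Take $\rho=\sqrt{j/(2\lambda)}$, with $j$ so large that $j/\rho\ge b$.
By Theorem~\ref{thm:identification} for a single site,
\[
 (1-|\sigma|^2/\rho)_+^j\,e^{(j/\rho-b)|\sigma|^2}
\]
is also the density of a Lee--Yang measure.
As $j\to\infty$ it tends to $e^{-\lambda|\sigma|^4-b|\sigma|^2}$, and it is bounded by this limit because $\log(1-u)+u\le-u^2/2$ on $[0,1)$.
Dominated convergence and Hurwitz's theorem give the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
A real matrix of norm at most one is a finite convex combination of orthogonal matrices.
Indeed, the singular value decomposition reduces this to diagonal matrices, and a point of the cube $[-1,1]^{n-1}$ is a convex combination of its vertices.
By \eqref{eq:anisotropy}, for each pair $x<y$ there are therefore $O_i\in\mathcal O$ and weights $p_i\ge0$ with sum one such that
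\begin{align*}
 J_{xy}\sigma_x^0\sigma_y^0+\sigma_x^\perp\cdot T_{xy}\sigma_y^\perp
 &=J_{xy}\sum_ip_i\,\sigma_x\cdot O_i\sigma_y\\
 &=\frac12\sum_i\bigl|\sqrt{p_iJ_{xy}}\,(\sigma_x+O_i\sigma_y)\bigr|^2-\frac{J_{xy}}2\bigl(|\sigma_x|^2+|\sigma_y|^2\bigr).
\end{align*}
Summing over the pairs puts \eqref{eq:general} in the form of Theorem~\ref{thm:identification}, with $\nu_x=e^{-\gamma_x|\sigma|^2/2}\mu_x$.
Hence $Z$ has no zero in $\D^\Lambda$.
The factor $e^{-\gamma_x|\sigma|^2/2}$ is constant on a sphere, and it only changes $b$ in the quartic measure.
The last assertion thus follows from Lemma~\ref{lem:examples}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} to the unit sphere, with $T_{xy}=J_{xy}I$ and $h_x=\zeta_xe_0$.
The symmetry $\sigma\mapsto-\sigma$ gives $Z(-\zeta)=Z(\zeta)$, so in a uniform field there are no zeros in the left half-plane either.
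\end{proof}

\begin{remark}
\label{rem:bond}
Completing the square is essential to the argument.
The polynomial $P=(h_1\cdot h_1)(h_2\cdot h_2)$ has no zero in $\D^2$, but
\[
 e^{t\nabla_1\cdot\nabla_2}P=P+4t\,h_1\cdot h_2+2nt^2.
\]
At $h_1=h_2=\zeta e_0$, this vanishes when $\zeta^2=t(-2\pm\sqrt{4-2n})$.
For $n\ge3$ and $t>0$, some such $\zeta$ has positive real part.
This is the reason for the Gaussian factor in the hypothesis of Theorem~\ref{thm:general}.
For isotropic couplings and $n\le2$, it suffices that $\mu_x$ itself be a Lee--Yang measure \cite{Newman74,LS}.
We do not decide whether that weaker hypothesis suffices for $n\ge3$.
\end{remark}

\begin{proposition}[Optimality of the anisotropy condition]
\label{prop:sharp}
Let $n\ge2$ and $\|T\|>J\ge0$.
For some $\beta>0$, the partition function $Z_\beta(\zeta)$ of two unit spins with couplings $\beta J$ and $\beta T$, in the uniform field $\zeta e_0$, has a zero with $\Re\zeta>0$.
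\end{proposition}

\begin{proof}
Suppose not.
Then $Z_\beta(\beta\zeta)^{1/\beta}$ has a holomorphic branch on $\Re\zeta>0$ that is positive on the real axis and bounded by $\exp(J+\|T\|+2|\zeta|)$.
For real $\zeta>0$, it converges to $e^{E(\zeta)}$ as $\beta\to\infty$, where
\[
 E(\zeta)=\max_{|\sigma_1|=|\sigma_2|=1}\bigl\{J\sigma_1^0\sigma_2^0+\sigma_1^\perp\cdot T\sigma_2^\perp+\zeta(\sigma_1^0+\sigma_2^0)\bigr\}.
\]
By Vitali's theorem, $E$ is real analytic on $(0,\infty)$.
Since $|\sigma_1^\perp||\sigma_2^\perp|\le(1-\sigma_1^0)+(1-\sigma_2^0)$, we have $E(\zeta)=J+2\zeta$ for $\zeta\ge\|T\|$, and hence for all $\zeta>0$.
But transverse spins give $E(\zeta)\ge\|T\|$, a contradiction for small $\zeta$.
\end{proof}

\section{Consequences}
\label{sec:consequences}

The standard applications of the Lee--Yang theorem now hold for every $n$.
We give two of them.
The first deduction is due to Newman \cite{Newman75}.

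\begin{corollary}[Gaussian bounds]
\label{cor:gaussian}
Consider the Gibbs probability measure of Theorem~\ref{thm:general} at $h=0$, and let $X=\sum_xc_x\sigma_x^0$ with $c_x\ge0$.
Then $1/\E e^{\sqrt sX}$ is the Laplace transform of a generalized gamma convolution.
For $j\ge1$, the cumulants and moments of $X$ satisfy
\[
 (-1)^{j-1}\kappa_{2j}(X)\ge0,\qquad
 \E X^{2j}\le\frac{(2j)!}{2^jj!}\,(\E X^2)^j.
\]
\end{corollary}

\begin{proof}
The law of $X$ is even.
By Theorem~\ref{thm:general}, and Hurwitz's theorem if some $c_x$ vanish, Lemma~\ref{lem:product} applies to it.
Taking logarithms in \eqref{eq:product} gives $\kappa_{2j}/(2j)!=(-1)^{j-1}j^{-1}\sum_ib_i^{-j}$.
The coefficient of $\zeta^{2j}$ in the product is at most $(\sum_ib_i^{-1})^j/j!$, and $\sum_ib_i^{-1}=\E X^2/2$.
\end{proof}

The second deduction uses the subharmonicity method of Penrose and Lebowitz \cite{PL}.
For $n\le3$, exponential decay in a field was proved in \cite{FR2}.
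Lees and Taggi \cite{LT} obtained it for all $n\ge2$ for the transverse components.
The bound below includes the longitudinal component.

\begin{corollary}[Analyticity and exponential decay]
\label{cor:decay}
Let $n,d\ge1$ and $\beta>0$.
For finite $\Lambda\subset\mathbb Z^d$, consider \eqref{eq:model} in a uniform field $\zeta$, with $J_{xy}=\beta$ for nearest neighbors and $J_{xy}=0$ otherwise.
The pressure $\lim|\Lambda|^{-1}\log Z$, taken along cubes, is holomorphic in $\Re\zeta>0$.
There are $c,C_0>0$, depending only on $n,d,\beta$, such that for all $\Lambda$, all real $\zeta>0$, and all components $a,b$,
\[
 |\Cov(\sigma_x^a,\sigma_y^b)|\le C_0(1+\zeta^{-2})\exp\bigl\{-c\min(\zeta,1)\,\|x-y\|_1\bigr\}.
\]
\end{corollary}

\begin{proof}
Regard $Z$ as a function of $h\in\D^\Lambda$.
Let $K(w)$ be the derivative $\partial^2\log Z/\partial h_x^a\partial h_y^b$ at the uniform field $we_0$.
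It is holomorphic in $\Re w>0$ and equals the covariance for real $w$.
Put $N=\|x-y\|_1$.

\emph{Bounds in the half-plane.}
Let $u=(1,i\omega)$ and $u'=(1,i\omega')$, where $\omega,\omega'$ are real vectors of length at most one.
Adding $ru$ to $h_x$ keeps $h$ in $\D^\Lambda$ when $\Re r\ge0$.
Applying \eqref{eq:stieltjes} to the polynomials of Theorem~\ref{thm:identification} and passing to the limit, we see that $\phi=u\cdot\nabla_x\log Z$ has nonnegative real part on $\D^\Lambda$.
At the uniform field $e_0$, it is the expectation of $u\cdot\sigma_x$, so $|\phi|\le1$ there.
The Schwarz lemma for the half-plane then gives, at the uniform field $we_0$,
\begin{equation}
 |\phi|\le\frac{|w+1|+|w-1|}{|w+1|-|w-1|}\le\frac{|1+w|^2}{\Re w}.
 \label{eq:magnetization}
\end{equation}
With $u=e_0$, this bounds the derivative of $|\Lambda|^{-1}\log Z$ locally uniformly in $w$ and uniformly in $\Lambda$.
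The pressure exists for real fields by the usual subadditivity argument, so Vitali's theorem proves the first assertion.

Starting from the uniform field $we_0$, we may add $ru'$ to $h_y$ for all $\Re r>-\Re w/2$.
The Schwarz--Pick lemma in $r$ gives $|u'\cdot\nabla_y\phi|\le2|\phi|/\Re w$.
Each coordinate vector is a linear combination of vectors $(1,i\omega)$ whose coefficients have total modulus one.
Hence
\begin{equation}
 |K(w)|\le2|1+w|^2/(\Re w)^2.
 \label{eq:covariance-bound}
\end{equation}

\emph{Large real fields.}
Let $c_{xy}$ be the largest total variation distance between the conditional laws of $\sigma_x$ for two configurations that differ only at $y$.
We use Dobrushin's covariance estimate \cite[Proposition~8.34]{Georgii}: if $\sup_x\sum_yc_{xy}<1$, then functions of $\sigma_x$ and of $\sigma_y$ with values in $[-1,1]$ have covariance at most $\sum_{j\ge0}(\mathbf c^j)_{xy}$ in modulus, where $\mathbf c=(c_{xy})$.

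For real $w$, the conditional law of a spin is proportional to $e^{H\cdot\sigma}\dd\sigma$, with $|H-we_0|\le2d\beta$.
It concentrates at $H/|H|$ as $|H|\to\infty$.
Thus the supremum $\delta(w)^2$ of the trace of its covariance matrix over these $H$ tends to zero as $w\to\infty$.
The derivative in $H$ of the probability of an event is a covariance, and has norm at most $\delta(w)$.
Consequently $c_{xy}\le2\beta\delta(w)$ for neighbors, and $c_{xy}=0$ otherwise.
Choose $w_1\ge1$ such that $4d\beta\delta(w)\le1/2$ for $w\ge w_1$.
Then
\begin{equation}
 |K(w)|\le\sum_{j\ge N}2^{-j}=2^{1-N},\qquad w\ge w_1.
 \label{eq:large-field}
\end{equation}

\emph{Interpolation.}
It remains to treat $0<\zeta<w_1$.
Put
\[
 \psi(s)=\frac{\zeta^2K(\zeta/2+s)}{8(1+\zeta/2+s)^2},\qquad\Re s>0.
\]
By \eqref{eq:covariance-bound}, $|\psi|\le1$, and by \eqref{eq:large-field}, $|\psi|\le2^{-N}$ on $[w_1,\infty)$.
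In the half-plane slit along this ray, the harmonic measure of the slit is $(2/\pi)\Re\arcsin(s/w_1)$.
At $s=\zeta/2$ it is at least $\zeta/(\pi w_1)$.
The two-constants theorem therefore gives
\[
 |K(\zeta)|\le8(1+\zeta)^2\zeta^{-2}\,2^{-N\zeta/(\pi w_1)}.
\]
Together with \eqref{eq:large-field}, this is the stated bound.
\end{proof}

\end{document}
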